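\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Po}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\tK}{\widetilde{\mathcal K}}
\newcommand{\U}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{knownthm}{Theorem}
\renewcommand{\theknownthm}{\Alph{knownthm}}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}
\title{Exceptional sets for Dirac operators and Krein systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the eigenfunctions of a half-line Dirac operator with potential in $L^2(W\,dt)$ are bounded outside a set of energies of zero capacity, the capacity being determined by the weight $W$. Conversely, every $G_\delta$ set of zero capacity is exactly the set where Ces\`aro boundedness fails for some such potential. The proofs use Krein systems.
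\end{abstract}

\section{Introduction}
\subsection{Main result}
Let $p,q$ be real locally summable functions on $\R_+=[0,\infty)$. For $\lambda\in\R$, denote by $f(\cdot,\lambda)$ the solution of the Dirac equation
\begin{equation}\label{dirac}
\begin{pmatrix}0&1\\-1&0\end{pmatrix}f'+Qf=\lambda f,\qquad Q=\begin{pmatrix}-q&p\\p&q\end{pmatrix},
\end{equation}
with $f(0,\lambda)=(1,0)^T$. P.~Gubkin \cite{G} proved that if $Q\in L^2$, then
\begin{equation}\label{ces}
\sup_{r>0}\frac1r\int_0^r|f(t,\lambda)|^2\,dt<\infty
\end{equation}
for Lebesgue almost every $\lambda$. We replace ``almost every'' by the best possible condition in terms of the decay of $Q$, and we describe all sets on which \eqref{ces} can fail.

\begin{defn}
A \emph{weight} is a continuous nondecreasing function $W\colon\R_+\to[1,\infty)$ with $W(2t)\le3W(t)$. For $u\in L^2(\R)$ put $\|u\|_W^2=\frac1{2\pi}\int_\R|\hat u(t)|^2W(|t|)\,dt$. The \emph{capacity} of a set $E\subset\R$ is
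\[
\Capa_W(E)=\inf\{\|u\|_W^2:\ u\text{ is real and }u\ge1\text{ a.e. on an open set containing }E\}.
\]
\end{defn}
For $W\equiv1$ this is the outer Lebesgue measure. For $W=(1+t)^\alpha$ the sets of zero capacity are those of zero Riesz capacity with kernel $|x|^{\alpha-1}$ if $0<\alpha<1$, and those of zero logarithmic capacity if $\alpha=1$; see \cite{AH}.

\begin{thm}\label{T1}
Let $W$ be a weight and
\begin{equation}\label{hyp}
\int_0^\infty\bigl(p(t)^2+q(t)^2\bigr)W(t)\,dt<\infty.
\end{equation}
Then for all real $\lambda$ outside a set of zero capacity $\Capa_W$, every solution of \eqref{dirac} is bounded on $\R_+$, and $|f(t,\lambda)|$ has a finite nonzero limit as $t\to\infty$.
\end{thm}

\begin{thm}\label{T2}
For a weight $W$ and a set $E\subset\R$ the following are equivalent:
\begin{enumerate}
\item[$(a)$] $E$ is a $G_\delta$ set and $\Capa_W(E)=0$;
\item[$(b)$] for some $Q$ satisfying \eqref{hyp}, $E$ is the set of all $\lambda$ for which \eqref{ces} fails.
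\end{enumerate}
\end{thm}

Every $Q\in L^2$ satisfies \eqref{hyp} with some unbounded weight. So Theorem \ref{T1} reduces the exceptional set of \cite{G} for every square-summable potential, besides removing the averaging. Any set of zero capacity lies in a $G_\delta$ set of zero capacity, hence Theorem \ref{T2} shows that Theorem \ref{T1} is sharp for each $W$. For $W\equiv1$ it says that the exceptional sets in Gubkin's theorem are precisely the $G_\delta$ sets of measure zero.

\subsection{Earlier results}
Boundedness of $f(\cdot,\lambda)$ for Lebesgue almost every $\lambda$ is the nonlinear Carleson problem, posed by C.~Muscalu, T.~Tao and C.~Thiele \cite{MTT}, who solved it in a Cantor group model. The case $Q\in L^p$, $p<2$, goes back to M.~Christ and A.~Kiselev \cite{CK}. For $L^2$ potentials an almost everywhere convergence theorem was published by A.~Poltoratski \cite{P1}. As reported in \cite{BN}, G.~Mnatsakanyan found an error there, and a new version of the proof is available as a preprint. A maximal estimate under additional restrictions appears in \cite{P2}. S.~Denisov \cite{D2} showed that the phases of the solutions may diverge everywhere, which is why Theorem \ref{T1} concerns moduli. R.~Bessonov and A.~Nicolau \cite{BN} strengthened the Ces\`aro asymptotics of M\'at\'e, Nevai and Totik \cite{MNT} on which \cite{G} is modelled.

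These results refer to Lebesgue measure, and we claim no priority for the almost everywhere statement. We need it in a uniform quantitative form, Proposition \ref{Leb}, which we prove in full without using \cite{P1,P2}.

Smaller exceptional sets have been studied through Hausdorff dimension: by C.~Remling \cite{R} and by Christ and Kiselev \cite{CK} for Schr\"odinger operators, and by D.~Damanik, S.~Guo and D.~Ong \cite{DGO} for polynomials orthogonal on the circle. For the weight $(1+t)^\alpha$ the bound of this type is $\dim E\le1-\alpha$. Zero capacity implies this bound and is strictly stronger. It also makes sense for slowly growing weights, where the dimension gives no information. For Fourier series the corresponding capacity theorems are due to A.~Beurling \cite{B} and to R.~Salem and A.~Zygmund \cite{SZ}. Theorem \ref{T1} is their nonlinear counterpart.

\subsection{Krein systems}
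For $a\in L^2_{\rm loc}(\R_+)$ and $\omega=[s,t]\subset\R_+$, define the transfer matrix $X_\omega(z)$ by
\begin{equation}\label{krein}
\partial_tX_{[s,t]}=\begin{pmatrix}iz&-\ol{a(t)}\\-a(t)&0\end{pmatrix}X_{[s,t]},\qquad X_{[s,s]}=I.
\end{equation}
The solutions of the Krein system with coefficient $a$ are $(P(r,z),P_*(r,z))^T=X_{[0,r]}(z)(1,1)^T$. For real $x$ we have $|P(r,x)|=|P_*(r,x)|$, and we put
\[
d_\omega(x)=\log\|X_\omega(x)\|.
\]
Let $PW_r$ be the space of functions $\int_0^rh(s)e^{isz}ds$ with $h\in L^2[0,r]$. We use the following facts from M.~G.~Krein's theory; see \cite{D1}.

\begin{knownthm}\label{TA}
$(a)$ There is a measure $\sigma$ on $\R$, the spectral measure of the system, such that $\U h=\int_0^\infty h(s)P(s,\cdot)\,ds$ defines an isometry from $L^2(\R_+)$ into $L^2(\sigma)$. It maps $L^2[0,r]$ onto $PW_r$.

$(b)$ If $w\ge0$ and $w-1\in L^1(\R)$, then $w\,dx/2\pi$ is the spectral measure of a Krein system with a continuous coefficient.
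\end{knownthm}

Theorems \ref{T1} and \ref{T2} are consequences of the next two results.

\begin{thm}\label{T3}
For every weight $W$ and $0<\eta\le1$,
\[
\Capa_W\Bigl\{x\in\R:\ \sup_{\omega}d_\omega(x)>\eta\Bigr\}\le C(\eta,W)\int_0^\infty|a(t)|^2W(t)\,dt.
\]
\end{thm}

\begin{thm}\label{T4}
Let $E$ be a $G_\delta$ set with $\Capa_W(E)=0$. There is a continuous $a$ with $\int_0^\infty|a|^2W\,dt<\infty$ such that $\frac1r\int_0^r|P(s,x)|^2ds$ tends to infinity as $r\to\infty$ for every $x\in E$, and is bounded in $r$ for every $x\in\R\setminus E$.
\end{thm}

\begin{corol}\label{sing}
If $\int_0^\infty|a|^2W\,dt<\infty$, then the singular part of $\sigma$ is carried by a set of zero capacity $\Capa_W$.
\end{corol}

\subsection{Open problems}
Theorem \ref{T2} describes the exact exceptional set for the averaged bound \eqref{ces}. For the unaveraged bound we determine which sets can be contained in the exceptional set, but we do not know whether every $G_\delta$ set of zero capacity can be equal to it. We also do not determine the best dependence on $\eta$ in Theorem \ref{T3}.

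\subsection{Structure of the paper}
Section \ref{S2} derives Theorems \ref{T1}, \ref{T2} and Corollary \ref{sing} from Theorems \ref{T3} and \ref{T4}. These two theorems are proved in Sections \ref{S3} and \ref{S4}.

\section{Dirac equation. Proof of Theorems \ref{T1} and \ref{T2}}\label{S2}
As in \cite{G}, put $a(2t)=-\frac12(p(t)-iq(t))$. A vector function $(f_1,f_2)$ solves \eqref{dirac} if and only if $e^{i\lambda t}(f_1+if_2,f_1-if_2)$, as a function of $r=2t$, solves the system in \eqref{krein} with $z=\lambda$. Therefore the fundamental matrix of \eqref{dirac} has norm $\|X_{[0,2t]}(\lambda)\|$, and
\[
|f(t,\lambda)|=|P(2t,\lambda)|.
\]
Condition \eqref{hyp} is equivalent to $\int|a|^2W<\infty$.

\begin{proof}[Proof of Theorem \ref{T1}]
Apply Theorem \ref{T3} to $a\one_{[S,\infty)}$ and let $S\to\infty$. We see that the set of $x$ with $\limsup_{s,t\to\infty}d_{[s,t]}(x)>\eta$ has zero capacity. The union of these sets over $\eta=1,\frac12,\frac13,\dots$ has zero capacity too (see Lemma \ref{cap}). Outside this union $d_{[s,t]}(x)\to0$ as $s,t\to\infty$, so $\sup_\omega d_\omega(x)<\infty$. Since $\|X_\omega(x)^{-1}\|=\|X_\omega(x)\|$, we have $\bigl|\log|P(t,x)|-\log|P(s,x)|\bigr|\le d_{[s,t]}(x)$. Hence $\log|P(t,x)|$ converges.
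\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The supremum in \eqref{ces} is lower semicontinuous in $\lambda$, so it is infinite on a $G_\delta$ set. This set has zero capacity by Theorem \ref{T1}. Thus $(b)$ implies $(a)$. The converse is Theorem \ref{T4}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sing}]
Let $\sup_\omega d_\omega(x)<\infty$; constants here depend on $x$. Then $|P(s,x)|$ is bounded above and below. By Lemma \ref{gron} below, $|P(s,x')-P(s,x)|\le\frac12|P(s,x)|$ for $s\le r$ and $|x'-x|\le c/r$. So $F=\U\bigl(\one_{[0,r]}\ol{P(\cdot,x)}\bigr)$ satisfies $|F(x')|\ge cr$ for such $x'$, while $\|F\|^2_{L^2(\sigma)}\le Cr$. It follows that $\sigma([x-h,x+h])=O(h)$ as $h\to0$. The singular part of $\sigma$ gives zero mass to the set of such points.
\end{proof}

\section{Maximal estimate for Krein systems. Proof of Theorem \ref{T3}}\label{S3}
The letters $C,c$ denote positive constants that may depend on $W$ but, unless stated otherwise, not on $a$. We write $\Po_yv$ for the convolution of $v$ with the Poisson kernel $\frac1\pi\frac{y}{x^2+y^2}$. Most of this section is devoted to the following statement.

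\begin{prop}\label{Leb}
For $0<\eta\le1$ we have $|\{x:\sup_\omega d_\omega(x)>\eta\}|\le C(\eta)\|a\|_2^2$.
\end{prop}

The scheme of its proof comes from L.~Carleson \cite{C} and from \cite{MTT}: one selects time-frequency regions according to their size and then sums the oscillations over all sizes. The orthogonality needed for the selection is supplied by entropy functions of the kind introduced by Bessonov and Denisov \cite{BD}.

\subsection{Preliminaries}
The transfer matrix has the form
\[
X_\omega=\begin{pmatrix}A^*_\omega&B^*_\omega\\B_\omega&A_\omega\end{pmatrix},\qquad\text{where }F^*(z)=e^{iz|\omega|}\ol{F(\bar z)}.
\]
For $\omega=[s,t]$ and $z=x+iy$, differentiation gives
\begin{equation}\label{CD}
\partial_t\bigl(|A|^2-|B^*|^2\bigr)=2y|B^*|^2,\qquad\partial_s\bigl(|A|^2-|B|^2\bigr)=-2y|B|^2.
\end{equation}
Thus $|A|^2\ge1+\max(|B|^2,|B^*|^2)$ for $y\ge0$. By Duhamel's formula, $X_\omega$ and $\partial_zX_\omega$ are bounded for $y\ge0$, and $X_\omega(x+iy)\to\operatorname{diag}(0,1)$ as $y\to\infty$ if $|\omega|>0$. Consequently the functions
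\[
\rho_\omega=B^*_\omega/A_\omega,\qquad\theta_\omega=B_\omega/A_\omega
\]
are analytic and Lipschitz in the closed upper half-plane, take values in a compact subset of the unit disc, and vanish as $y\to\infty$.

On the real line $|A|^2=1+|B|^2$ and $\|X\|=\|X^{-1}\|=|A|+|B|$. Hence $|B_\omega|=\sinh d_\omega$ and $|\rho_\omega|=|\theta_\omega|=\tanh d_\omega$. The function $d_\omega(x)$ is subadditive in $\omega$, and $d_{[s,t]}\le d_{[0,s]}+d_{[0,t]}$. The nonlinear Plancherel identity (see \cite{D1,MTT}) gives
\begin{equation}\label{planch}
\int_\R|\theta_\omega|^2dx\le\int_\R\log|A_\omega|^2dx=2\pi\int_\omega|a|^2dt.
\end{equation}

\begin{lemma}\label{gron}
Let $x\in\R$ and $d_{\omega'}(x)\le M$ for all $\omega'\subset\omega$. If $|z-x||\omega|\le1$, then $\|X_\omega(z)-X_\omega(x)\|\le C(M)|z-x||\omega|$.
\end{lemma}
\begin{proof}
Apply Gronwall's inequality to
\[
X_{[s,t]}(z)=X_{[s,t]}(x)+i(z-x)\int_s^tX_{[u,t]}(x)\operatorname{diag}(1,0)X_{[s,u]}(z)\,du.\qedhere
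\]
\end{proof}

In Proposition \ref{Leb} it is enough to consider $\omega\subset[0,T]$ and then let $T\to\infty$. Until the end of Section \ref{S35} we fix $T$ and a finite set $\mathcal T\subset[0,T]$, and write $\rho_t=\rho_{[0,t]}$, $\theta_t=\theta_{[t,T]}$.

\subsection{Two entropy functions}
Put $\ell(\zeta)=-\log(1-|\zeta|^2)$ and $\gamma(\zeta)=|\zeta|^2/(1-|\zeta|^2)$. In the closed upper half-plane define
\[
\K_t=\log|A_{[0,t]}|^2-\ell(\rho_t),\qquad\tK_t=\log|A_{[0,T]}|^2-\log|A_{[t,T]}|^2+\ell(\theta_t).
\]
Both functions are bounded and continuous. The first is superharmonic and vanishes on $\R$. The second is subharmonic and equals $\log|A_{[0,T]}|^2$ on $\R$. By \eqref{CD}, both are nondecreasing in $t$:
\[
\partial_t\K_t=2y\gamma(\rho_t),\qquad\partial_t\tK_t=2y\gamma(\theta_t).
\]

\begin{lemma}\label{comp}
We have $\K_t\le\tK_t$. If $t<t'\le T$ and $y(t'-t)\ge2$, then
\[
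\tK_t(x+iy)\le\K_{t'}(x+iy)+4e^{-y(t'-t)/2}.
\]
\end{lemma}
\begin{proof}
Since $A_{[0,T]}=A_{[0,u]}A_{[u,T]}(1+\rho_u\theta_u)$, we have
\[
e^{\tK_u-\K_u}=1+\frac{|\rho_u+\bar\theta_u|^2}{(1-|\rho_u|^2)(1-|\theta_u|^2)}\le(1+2\gamma(\rho_u))(1+2\gamma(\theta_u))\le\bigl(1+\gamma(\rho_u)+\gamma(\theta_u)\bigr)^2.
\]
The equality proves the first claim. Suppose that $\delta=\tK_t-\K_{t'}>0$ at the point $x+iy$. For $u\in[t,t']$ put $h(u)=(\tK_u-\tK_t)-(\K_{t'}-\K_u)$. Both brackets are nonnegative, so $\tK_u-\K_u\ge\delta+|h(u)|$. Therefore
\[
h'(u)=2y\bigl(\gamma(\rho_u)+\gamma(\theta_u)\bigr)\ge2y\bigl(e^{(\delta+|h(u)|)/2}-1\bigr).
\]
Separating variables, we get
\[
2y(t'-t)\le\int_\R\frac{dh}{e^{(\delta+|h|)/2}-1}=-4\log(1-e^{-\delta/2}).
\]
Hence $\delta\le-2\log(1-e^{-y(t'-t)/2})\le4e^{-y(t'-t)/2}$.
\end{proof}

\subsection{Selection of intervals}
Put $y_m=2^{-m}$, $m\in\mathbb Z$. Let $\zeta_m$ be independent Cauchy random variables with scales $y_{m+1}$. On the product of their probability space with $(\R,dx)$ define
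\[
\xi_m=x+\sum_{n\ge m}\zeta_n,\qquad Z_m=\xi_m+iy_m,\qquad Z_\infty=x.
\]
Let $\E$ be the integral over this $\sigma$-finite space, and let $\mathcal F_m$ be generated by $\xi_n$, $n\le m$. By translation invariance, $\xi_m$ is distributed according to Lebesgue measure and is independent of the sequence $(\zeta_n)$. This has two consequences.

First, $\xi_{m+1}=\xi_m-\zeta_m$ with $\zeta_m$ independent of $\mathcal F_m$. So bounded harmonic functions of $Z_m$ are martingales, $\K_t(Z_m)$ is a supermartingale, and $\tK_t(Z_m)$ is a submartingale. We apply optional stopping only on sets of finite measure.

Second, for $n\le m$ and given $\xi_m=x'$, the variable $\xi_n-x'$ is Cauchy with scale $y_n-y_m<y_n$. For an interval $J$ put $\phi_J(x)=(1+\dist(x,J)/|J|)^{-2}$. If $|J|=y_n$, then
\begin{equation}\label{hit}
\tfrac14\one_J(x')\le\mathbb P(\xi_n\in J\mid\xi_m=x')\le4\phi_J(x').
\end{equation}

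Below $I,J$ are dyadic intervals, and $RI$ is the concentric dilate of $I$. Set
\[
v_t(I)=\max_{n=1,2,3}\ \sup\bigl\{|I|^n|\rho_t^{(n)}(x+iy)|:\ x\in3I,\ |I|\le y\le2|I|\bigr\}.
\]
Since $\rho_t$ is Lipschitz, $v_t(I)\le C(a,T)|I|$. If $|I|=y_m$, then on the event $\xi_m\in I$
\begin{equation}\label{gain}
\K_t(Z_m)-\E\bigl[\K_t(Z_{m+1})\,|\,\mathcal F_m\bigr]\ge\E\bigl[|\rho_t(Z_{m+1})-\rho_t(Z_m)|^2\,|\,\mathcal F_m\bigr]\ge c_0v_t(I)^2
\end{equation}
with an absolute $c_0>0$. The first inequality holds because $\ell(\zeta)-|\zeta|^2$ is convex. For the second, differentiate the Poisson representation of $\rho_t-\rho_t(Z_m)$ from the line $y=y_{m+1}$ and use the Cauchy--Schwarz inequality.

For $k\ge1$ let $L_k=C_0k$, where $C_0\ge4$ is an absolute constant such that $4e^{-L_k/4}\le c_04^{-k}/16$ for all $k$. Given a family $\Lambda$ of pairs $(s,J)$, call $I$ \emph{$k$-free at time $t$} if
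\[
\sum\bigl\{\phi_J(x):\ (s,J)\in\Lambda,\ |J|\ge|I|,\ 0\le t-s\le L_k/|I|\bigr\}\le\tfrac1{32}\quad\text{for all }x\in I.
\]

\begin{lemma}\label{select}
For each $k\ge1$ there is a finite family $\Lambda_k$ of pairs $(s,J)$, $s\in\mathcal T$, such that $\sum_{\Lambda_k}|J|\le C4^k\|a\|_2^2$ and, for all $t\in\mathcal T$ and all dyadic $J$,
\begin{equation}\label{carl}
\sum\bigl\{v_t(I)^2|I|:\ I\subset J,\ I\text{ is $k$-free at time $t$ for }\Lambda_k\bigr\}\le4^{-k}|J|.
\end{equation}
\end{lemma}
\begin{proof}
Start with the empty family and go through $t\in\mathcal T$ in increasing order. As long as \eqref{carl} fails for some $J$ with respect to the current family, add $(t,J)$ to it. Pairs added at later times do not affect freeness at time $t$. The left side of \eqref{carl} is at most $C(a,T)|J|^3$, so the selected intervals have lengths bounded from below. It therefore suffices to bound $\sum|J_j|$ for each finite initial list $(s_1,J_1),\dots,(s_N,J_N)$; the same bound shows that the process stops.

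Let $|J_j|=y_{m_j}$. For $i<j$ let $\nu_{ij}$ be the least integer $m\ge m_i$ with $s_j-s_i\le L_k2^m$. Call $j$ \emph{visited} if $\xi_{m_j}\in J_j$. Recursively, with $\min\emptyset=\infty$, put
\[
\tau_j^-=\min\{\nu_{ij}:\ i<j,\ i\text{ is active}\},
\]
and call $j$ \emph{active} if it is visited and $m_j<\tau_j^-$. Finally, put
\[
\tau_j^+=\min\{\nu_{jl}:\ l>j,\ l\text{ is visited},\ m_l<\nu_{jl}\}\ge m_j.
\]
By induction, $\tau_j^-$ is a stopping time and the event that $j$ is active lies in $\mathcal F_{m_j}$. The measure of this event is at most $|J_j|$. Also $\tau_j^+$ is a stopping time, because the inequality $\nu_{jl}\le m$ in its definition forces $m_l<m$.

If $i<j$ are active and $l>j$, then $m_j<\nu_{ij}\le\nu_{il}$, which gives $\nu_{jl}\le\nu_{il}$. So $\tau_l^-=\nu_{jl}$, where $j$ is the last active index before $l$. Hence the active index following $j$ is the first visited $l>j$ with $m_l<\nu_{jl}$. As $\nu_{jl}$ is nondecreasing in $l$, consecutive active indices $j<l$ satisfy $\tau_j^+=\tau_l^-=\nu_{jl}$, and $\tau_j^+=\infty$ for the last active $j$.

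Write $\K_j(m)=\K_{s_j}(Z_m)$ and $\tK_j(m)=\tK_{s_j}(Z_m)$. For consecutive active $j<l$ we claim that
\[
\K_j(m_j)-\K_l(\tau_l^-)\le\tK_j(m_j)-\tK_j(\tau_j^+)+4e^{-L_k/4}.
\]
If $\nu_{jl}=m_j$, this follows from the monotonicity of $\K_t$ in $t$. Otherwise $y_{\nu_{jl}}(s_l-s_j)>L_k/2$, and it follows from Lemma \ref{comp}. For the first active $j$ we have $\K_j(\tau_j^-)=0$. For the last one, $\K_j(m_j)\le\tK_j(m_j)$ and $\tK_j(\tau_j^+)=\log|A_{[0,T]}(x)|^2$. Summation gives
\[
\sum_{j\text{ active}}\bigl(\K_j(m_j)-\K_j(\tau_j^-)\bigr)\le\log|A_{[0,T]}(x)|^2+\sum_{j\text{ active}}\bigl(\tK_j(m_j)-\tK_j(\tau_j^+)+4e^{-L_k/4}\bigr).
\]
By \eqref{planch} and optional stopping, the integral of the right side is at most
\[
2\pi\|a\|_2^2+4e^{-L_k/4}\sum_j|J_j|.
\]
By \eqref{gain}, the integral of the left side is at least
\[
c_0\sum_j\sum_{m\ge m_j}\ \sum_{|I|=y_m}v_{s_j}(I)^2\int_I\mathbb P\bigl(j\text{ is visited},\ \tau_j^->m\mid\xi_m=x'\bigr)\,dx'.
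\]
Suppose that $I\subset J_j$ was free when $(s_j,J_j)$ was selected, and let $x'\in I$. The event $\tau_j^-\le m$ requires a visited $i<j$ with $|J_i|\ge|I|$ and $s_j-s_i\le L_k/|I|$. By \eqref{hit} its conditional probability is at most $4/32$, while $j$ is visited with conditional probability at least $1/4$. So the integrand is at least $1/8$. By the selection rule,
\[
\frac{c_0}84^{-k}\sum_j|J_j|\le2\pi\|a\|_2^2+4e^{-L_k/4}\sum_j|J_j|.
\]
The choice of $L_k$ allows us to absorb the last term.
\end{proof}

\subsection{Oscillation along vertical lines}
\begin{lemma}\label{tree}
Let $t\in[0,T]$ and $0<\eps\le1$. Let $\Omega$ be a family of dyadic intervals with $\sum_{I\in\Omega,\,I\subset J'}v_t(I)^2|I|\le\eps^2|J'|$ for all dyadic $J'$. For each dyadic $J$ and each $R\ge1$ there is a set $F$, $|F|\le C\eps^6R|J|$, with the following property. If $x\in RJ\setminus F$, $y_n\le y_m\le|J|$, and $\Omega$ contains every $I$ with $x\in3I$ and $y_n\le|I|\le y_m$, then
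\[
|\rho_t(x+iy_m)-\rho_t(x+iy_n)|\le C\eps^{1/2}.
\]
\end{lemma}
\begin{proof}
Note that $v_t(I)\le\eps$ for $I\in\Omega$. At each scale take a standard smooth partition of unity $\{\chi_I\}$ with $\chi_I$ supported in $2I$. Put
\[
\Psi_I(x)=\chi_I(x)\int_{|I|}^{2|I|}y\rho_t'(x+iy)\,dy,\qquad\psi_I=\Psi_I'.
\]
Then $\int\psi_I=0$ and $|I|^{-1}|\Psi_I|+|\psi_I|+|I||\psi_I'|\le Cv_t(I)$. The $y$-derivative of $\rho_t(x+iy)-iy\rho_t'(x+iy)$ is $y\rho_t''(x+iy)$. So, for $x,m,n$ as in the statement,
\begin{equation}\label{repr}
\Bigl|\rho_t(x+iy_m)-\rho_t(x+iy_n)-\sum_{y_n\le|I|<y_m}\psi_I(x)\Bigr|\le2\eps.
\end{equation}
Let $\Omega'$ consist of all $I\in\Omega$ with $|I|\le|J|$ and $3I\cap RJ\ne\emptyset$. Only intervals of $\Omega'$ contribute to \eqref{repr}. Put $g=\sum_{I\in\Omega'}\psi_I$.

For $|I|\le|I'|$ we have $|\langle\psi_I,\psi_{I'}\rangle|\le Cv_t(I)v_t(I')|I|^2/|I'|$, and the product is zero unless $2I$ meets $2I'$. Schur's test gives $\|\sum\psi_I\|_2^2\le C\sum v_t(I)^2|I|$ for any subfamily. In particular, $\|g\|_2^2\le C\eps^2R|J|$. On any interval $\Delta$, the sum of the terms with $|I|\le|\Delta|$ has squared $L^2(\Delta)$ norm at most $C\eps^2|\Delta|$, and the sum of the remaining terms oscillates by at most $C\eps$. Thus $\|g\|_{BMO}\le C\eps$. Interpolation between $L^2$ and $BMO$ (see \cite[Chapter IV]{S}) yields $\|g\|_{12}^{12}\le C\eps^{12}R|J|$.

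Using the bound for $\psi_I'$ when $|I|\ge y$, and the bound for $\Psi_I$ when $|I|<y$, we get
\[
\Bigl|\sum_{I\in\Omega',\,|I|\ge y}\psi_I(x)-\frac1{2y}\int_{x-y}^{x+y}g\Bigr|\le C\eps,\qquad y>0.
\]
Hence the sum in \eqref{repr} is at most $2Mg(x)+C\eps$ in modulus, where $M$ is the Hardy--Littlewood maximal operator. The set $F=\{Mg>\eps^{1/2}\}$ has the required measure, since $M$ is bounded on $L^{12}$.
\end{proof}

\subsection{Proof of Proposition \ref{Leb}}\label{S35}
Let $E_{\mathcal T}$ be the set of $x$ for which there is $t\in\mathcal T$ with
\begin{equation}\label{first}
d_{[0,t]}(x)>\eta/4,\qquad d_{[0,s]}(x)\le\eta/2\quad\text{for all }s\le t.
\end{equation}
If $d_\omega(x)>\eta$ for some $\omega\subset[0,T]$, then $d_{[0,s]}(x)$ exceeds $\eta/2$ for some $s\le T$. By continuity, $x\in E_{\mathcal T}$ for all sufficiently fine grids $\mathcal T$. Taking an increasing sequence of grids, we reduce the problem to the bound $|E_{\mathcal T}|\le C(\eta)\|a\|_2^2$.

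Let $k_0=k_0(\eta)$ be large and $c_1=1/300$. Freeness at level $k$ will refer to $\Lambda_k$. Let $\mathcal E$ be the union of the following sets:
\begin{enumerate}
\item the set where $\sum_{\Lambda_{k_0}}\phi_J>c_1$;
\item for $k>k_0$, the set where $\sum_{\Lambda_k}\phi_J\one_{\R\setminus8^kJ}>c_1$;
\item for $k\ge k_0$ and $(s,J)\in\Lambda_{k+1}$, the set $F$ of Lemma \ref{tree} for the time $s$, the interval $J$, $R=8^{k+1}$, $\eps=2^{-k}$, and the family of intervals that are $k$-free at time $s$.
\end{enumerate}
By Lemma \ref{select} and Chebyshev's inequality,
\[
|\mathcal E|\le C\Bigl(4^{k_0}+\sum_k4^k8^{-k}+\sum_k2^{-6k}8^k4^k\Bigr)\|a\|_2^2\le C4^{k_0}\|a\|_2^2.
\]
We show that $E_{\mathcal T}\subset\mathcal E$. Suppose that $x\notin\mathcal E$ and $t\in\mathcal T$ satisfy \eqref{first}. Then $d_\omega(x)\le1$ for all $\omega\subset[0,t]$. Put $r(m)=\rho_t(x+iy_m)$ and
\[
S_k(m)=\sum\bigl\{\phi_J(x):\ (s,J)\in\Lambda_k,\ |J|\ge y_m,\ 0\le t-s\le2L_k2^m\bigr\}.
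\]
This sum is nondecreasing in $m$ and vanishes for all sufficiently negative $m$. Fix an integer $N$. Let $n_k$ be the largest $m\le N$ such that $S_l(m)\le c_1$ for $k_0\le l\le k$. Then $N=n_{k_0}\ge n_{k_0+1}\ge\dots$.

If $x\in3I$, $x'\in I$ and $|J|\ge|I|$, then $\phi_J(x')\le9\phi_J(x)$. Consequently,
\begin{equation}\label{free}
\text{if $x\in3I$ and $|I|\ge y_{n_k}$, then $I$ is $k$-free at all times in }\mathcal T\cap[t-L_k/|I|,t].
\end{equation}
In particular, \eqref{carl} gives $v_t(I)\le2^{-k}$ for these $I$, and so
\begin{equation}\label{bloch}
|r(m)-r(m-1)|\le2^{-k},\qquad m\le n_k.
\end{equation}
We claim that
\begin{equation}\label{step}
|r(n_k)-r(n_{k+1})|\le C2^{-k/2}.
\end{equation}
Let $D$ be the least integer with $2^D\ge2^{k+2}L_{k+1}$, so $D\le Ck$. Write $n=n_{k+1}$ and $n'=n+D$. If $n_k\le n'$, then \eqref{step} follows from \eqref{bloch}. Let $n_k>n'$. Then $|r(n')-r(n)|\le Ck2^{-k}$ by \eqref{bloch}, and $S_{k+1}(n+1)>c_1$ by the maximality of $n$. Since $x$ is outside the sets (2), there is $(s,J)\in\Lambda_{k+1}$ with
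\[
x\in8^{k+1}J,\qquad|J|\ge y_{n+1}\ge y_{n'},\qquad0\le t-s\le4L_{k+1}2^n\le2^{-k}/y_{n'}.
\]
By \eqref{free}, every $I$ with $x\in3I$ and $y_{n_k}\le|I|\le y_{n'}$ is $k$-free at time $s$. Since $x$ is outside the sets (3),
\[
|\rho_s(x+iy_{n'})-\rho_s(x+iy_{n_k})|\le C2^{-k/2}.
\]
Now
\[
\rho_t=\frac{A^*_{[s,t]}\rho_s+B^*_{[s,t]}}{B_{[s,t]}\rho_s+A_{[s,t]}}.
\]
By Lemma \ref{gron}, at both points $x+iy_{n'}$ and $x+iy_{n_k}$ the matrix $X_{[s,t]}$ is within $C2^{-k}$ of $X_{[s,t]}(x)$. At $x$ we have $|A|+|B|\le e$ and $|A|-|B|\ge e^{-1}$, so the denominators are at least $1/4$ in modulus when $k_0$ is large. It follows that $|r(n')-r(n_k)|\le C2^{-k/2}$, and \eqref{step} is proved.

Next, $r(n_k)\to0$. This is clear if $n_k\to-\infty$. If $n_k=n$ for all large $k$, then \eqref{bloch} shows that $r(m)$ is constant for $m\le n$, and the constant must be zero. Summing \eqref{step} and letting $N\to\infty$, we obtain
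\[
\tanh d_{[0,t]}(x)=|\rho_t(x)|\le C2^{-k_0/2}.
\]
For large $k_0(\eta)$ this contradicts \eqref{first}.\qed

\subsection{Capacity}
If $W$ is bounded, then $\Capa_W$ is comparable to the outer Lebesgue measure, and Theorem \ref{T3} is Proposition \ref{Leb}. Let $W$ be unbounded. Put $t_{-1}=0$ and $t_0=1$. For $n\ge1$ let $t_n$ be the first point with $W(t_n)=2^nW(1)$. The doubling condition gives $2^{n-k}\le3(t_n/t_k)^{\log_23}$, and therefore
\begin{equation}\label{lac}
t_k\le2\cdot2^{-3(n-k)/5}\,t_n,\qquad0\le k\le n.
\end{equation}
For a sequence $h=(h_n)_{n\ge0}$ of nonnegative functions put
\[
\|h\|^2=\sum_n2^n\|h_n\|_2^2,\qquad Gh=\sum_n\Po_{1/t_n}h_n.
\]

\begin{lemma}\label{cap}
We have $\Capa_W\{Gh>\mu\}\le C\mu^{-2}\|h\|^2$ for $\mu>0$. A set $E$ has zero capacity if and only if $Gh=\infty$ on $E$ for some $h$ with $\|h\|<\infty$. In particular, a countable union of sets of zero capacity has zero capacity.
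\end{lemma}
\begin{proof}
By \eqref{lac}, $\sum_n2^{-n}e^{-2t/t_n}\le C2^{-m}\le C/W(t)$ for $t_{m-1}\le t\le t_m$. The Cauchy--Schwarz inequality on the Fourier side gives $\|Gh\|_W\le C\|h\|$. The set $\{Gh>\mu\}$ is open, so the first claim and the ``if'' part follow.

Let $u\ge1$ a.e. on an open set containing $E$, and $\|u\|_W<\infty$. Write $u=\sum_n\Po_{1/t_n}u_n$, where
\[
\hat u_n(t)=e^{|t|/t_n}\hat u(t)\one_{\{t_{n-1}<|t|\le t_n\}}.
\]
Put $h_n=\sup_{y>0}\Po_y|u_n|$. The maximal theorem gives $\|h\|\le C\|u\|_W$. For $x\in E$ we have $1\le\liminf_{y\to0}\Po_yu(x)\le Gh(x)$. If $\Capa_W(E)=0$, do this for a sequence of functions $u$ with summable norms and add the resulting sequences $h$. The last claim follows by adding sequences $h$ with small positive factors.
\end{proof}

We will also use the following inequality for $v\ge0$ and $\delta>0$:
\begin{equation}\label{disc}
\frac1{\delta^2}\iint_{|x'+iy-x|<\delta}\Po_{|y|}v(x')\,dx'dy\le C\,\Po_\delta v(x).
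\end{equation}
It holds because $\Po_y\one_{[x-\delta,x+\delta]}(\xi)\le C\delta^2/(\delta^2+(x-\xi)^2)$ for $0<y\le\delta$.

\subsection{End of the proof}
Let $\omega_n=[t_{n-1},t_n]$ and $d_n^*(x)=\sup_{\omega\subset\omega_n}d_\omega(x)$. Put
\[
U_n=\{d_n^*>\eta/8\},\qquad h_n=\one_{U_n}+|\theta_{\omega_n}|.
\]
Proposition \ref{Leb} for $a\one_{\omega_n}$ and \eqref{planch} give
\[
\|h\|^2\le C(\eta)\sum_n2^n\int_{\omega_n}|a|^2\le C(\eta)\int_0^\infty|a|^2W.
\]
By Lemma \ref{cap}, it remains to prove that $Gh(x)\le c_2\eta$ implies $\sup_\omega d_\omega(x)\le\eta$ for a sufficiently small absolute constant $c_2$.

Let $Gh(x)\le c_2\eta$, and suppose that $d_n^*(x)>\eta/4$ for some $n$. Take a shortest $\omega\subset\omega_n$ with $d_\omega(x)=\eta/4$. Lemma \ref{gron} applies to it and shows that $d_\omega(x')>\eta/8$ for $|x'-x|\le c\eta/t_n$. Then $\Po_{1/t_n}\one_{U_n}(x)\ge c\eta$, which is impossible for small $c_2$. So $d_n^*(x)\le\eta/4$ for all $n$.

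By Lemma \ref{gron} again, $\|X_{\omega_n}\|\le C$ in the disc of radius $1/t_n$ centred at $x$. For $z=x'+iy$ in the upper half of this disc,
\[
|B_{\omega_n}(z)|\le C|\theta_{\omega_n}(z)|,\qquad|B_{\omega_n}(\bar z)|\le e|B^*_{\omega_n}(z)|\le C|\rho_{\omega_n}(z)|.
\]
Both quantities are at most $C\Po_y|\theta_{\omega_n}|(x')$, since $|\rho_{\omega_n}|=|\theta_{\omega_n}|$ on $\R$. The subharmonicity of $|B_{\omega_n}|$ and \eqref{disc} give
\[
d_{\omega_n}(x)\le|B_{\omega_n}(x)|\le C\,\Po_{1/t_n}h_n(x).
\]
Thus $\sum_nd_{\omega_n}(x)\le Cc_2\eta\le\eta/2$. Any $\omega$ is a union of several whole intervals $\omega_n$ and at most two parts of such intervals. By subadditivity, $d_\omega(x)\le\eta/2+2\cdot\eta/4=\eta$.\qed

\section{Proof of Theorem \ref{T4}}\label{S4}
We construct a spectral density $e^{-u}/2\pi$ that vanishes on $E$ and whose logarithm has bounded Poisson means at every other point. The construction of $u$ adapts Z.~Zahorski's method \cite{Z} for functions with a prescribed set of infinite derivatives. We may assume that $E\ne\emptyset$.

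We may also assume that $W$ is unbounded. Indeed, if $|E|=0$, choose intervals $\Delta_j$ with $\sum|\Delta_j|<\infty$ that cover each point of $E$ infinitely often. Choose $t_0=1$ and $t_n\ge4t_{n-1}$ so that the intervals shorter than $1/t_n$ have total length at most $4^{-n}$ for $n\ge1$. Define a weight equal to $1$ on $[0,1]$, to $2^n$ at $t_n$, and to a power function between these points. Let $h_n$, $n\ge1$, be the indicator of the union of the $\Delta_j$ with $1/t_n\le|\Delta_j|<1/t_{n-1}$, and let $h_0=0$. Then $\|h\|<\infty$ and $Gh=\infty$ on $E$. So $E$ has zero capacity for this unbounded weight.

\subsection{Construction of the measure}
By Lemma \ref{cap}, there is $h$ with $\|h\|<\infty$ such that the functions $p_k=\Po_{1/t_k}h_k$ satisfy $\sum_kp_k=\infty$ on $E$. Note that $|p_k'|\le t_kp_k$.

Write $E$ as the intersection of decreasing open sets $O_m$. Take a Whitney decomposition of each $O_m$ into intervals $I$ with $|I|\le1$ and $3I\subset O_m$, such that each point belongs to finitely many $3I$. List the intervals of all these decompositions as $I_1,I_2,\dots$. A point of $E$ lies in infinitely many $I_j$, and any other point lies in finitely many $3I_j$.

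Choose Lipschitz functions $\one_{I_j}\le\chi_j\le\one_{2I_j}$ with $|\chi_j'|\le2/|I_j|$. Choose integers $k_j\ge j$ with
\[
t_{k_j}\ge1/|I_j|,\qquad\sum_{k\ge k_j}2^k\|h_k\|_2^2\le4^{-j}|I_j|.
\]
Put $\psi_{jk}=\chi_j\min(p_k,2^{-j})$ for $k\ge k_j$. Then $|\psi_{jk}'|\le3t_k\min(p_k,2^{-j})$ a.e. Define
\[
u_j=\min\Bigl(1,\sum_{k\ge k_j}\psi_{jk}\Bigr),\qquad u=\sum_ju_j,\qquad u^{(n)}=\sum_j\min\Bigl(1,\sum_{k_j\le k\le n}\psi_{jk}\Bigr).
\]
The function $u$ is lower semicontinuous, and $u_j=1$ on $E\cap I_j$. Hence
\begin{equation}\label{onE}
\lim_{x'\to x}u(x')=\infty,\qquad x\in E.
\end{equation}
Next, $\|u_j\|_2\le2^{-j}|I_j|^{1/2}$ and $\|u_j\|_1\le2^{1-j}|I_j|$. So $u\in L^1\cap L^2$, and $\Po_yu_j\le2^{-j}$ outside $3I_j$ for every $y>0$. Since $u_j\le1$, we get
\begin{equation}\label{offE}
\sup_{y>0}\Po_yu(x)<\infty,\qquad x\notin E.
\end{equation}
Put $\eps_k=\#\{j:k_j\le k\}\,\|h_k\|_2$. Minkowski's inequality gives $\sum_k2^k\eps_k^2\le1$. From the definitions, $0\le u^{(n)}\le\min(u,n)$ and
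\begin{equation}\label{approx}
\|u-u^{(n)}\|_2\le\sum_{k>n}\eps_k,\qquad\|(u^{(n)})'\|_2\le3\sum_{k\le n}t_k\eps_k.
\end{equation}
Finally, by \eqref{lac},
\begin{equation}\label{log}
|u^{(n)}(x)-u^{(n)}(x')|\le\sum_{k\le n}\min(1,3t_k|x-x'|)\le C\log(2+t_n|x-x'|).
\end{equation}

Since $e^{-u}-1\in L^1$, Theorem \ref{TA} provides a Krein system with a continuous coefficient $a$ and spectral measure $d\sigma=e^{-u}dx/2\pi$. Let $\Phi$ be the function in the Hardy space $H^2$ with $\operatorname{Re}\Phi=u/2$ on $\R$, and let $\Pi=e^\Phi$. Then $|\Pi(x+iy)|^2=\exp\Po_yu(x)\ge1$ and $d\sigma=|\Pi|^{-2}dx/2\pi$.

\subsection{Ces\`aro means}
By Theorem \ref{TA},
\[
\int_0^r|P(s,x)|^2ds=\max\bigl\{|F(x)|^2:\ F\in PW_r,\ \|F\|_{L^2(\sigma)}=1\bigr\}.
\]
We estimate this maximum by the methods of \cite{MNT,G}.

For $x\in E$ take $F(z)=\int_0^re^{is(z-x)}ds$. Then $F(x)=r$, and $|F|^2/2\pi r$ is the Fej\'er kernel centred at $x$. By \eqref{onE}, $\|F\|^2_{L^2(\sigma)}=o(r)$. So $\frac1r\int_0^r|P(s,x)|^2ds\to\infty$.

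Now let $F\in PW_r$ and $\|F\|_{L^2(\sigma)}=1$. Then $F/\Pi\in H^2$ has squared norm $2\pi$, so $|F(z)|^2\le|\Pi(z)|^2/(2\operatorname{Im}z)$ in the upper half-plane. The same holds for $e^{irz}\ol{F(\bar z)}$. Therefore
\[
\log|F(x'+iy)|^2\le2-\log(2|y|)+\Po_{|y|}u(x'),\qquad0<|y|\le1/r.
\]
Average this over the disc of radius $1/r$ centred at $x$. Subharmonicity and \eqref{disc} give $|F(x)|^2\le Cr\exp\bigl(C\Po_{1/r}u(x)\bigr)$. By \eqref{offE}, the Ces\`aro means are bounded for every $x\notin E$.

\subsection{Decay of the coefficient}
The next lemma is a form of Szeg\H{o}'s extremal property.

\begin{lemma}\label{tail}
If $g-1\in PW_r$, then $\int_r^\infty|a|^2dt\le\frac1{2\pi}\|g/\Pi-1\|_2^2$.
\end{lemma}
\begin{proof}
We have $\Pi-1\in L^2(\sigma)$, since $|1-1/\Pi|\le|\Phi|$. Let $F(z)=\int_0^t\varphi(s)e^{isz}ds$ with $\varphi\in C_c^\infty(0,t)$. Then $F/\Pi\in H^1$, and hence $\int F\ol\Pi\,d\sigma=\frac1{2\pi}\int F/\Pi\,dx=0$.

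The isometry $\U$ gives $F(z)=\int F(x)\int_0^tP(s,z)\ol{P(s,x)}\,ds\,d\sigma(x)$. The inner integral is computed by the Christoffel--Darboux formula, which follows from \eqref{krein} by differentiation. For $z=iy$ we obtain
\[
yF(iy)=\int_\R\frac{yF(x)}{y+ix}\Bigl(P_*(t,iy)\ol{P_*(t,x)}-P(t,iy)\ol{P(t,x)}\Bigr)d\sigma(x).
\]
As $y\to\infty$, we have $yF(iy)\to0$, $P_*(t,iy)\to1$ and $P(t,iy)\to0$. Thus $\int F\ol{P_*(t,\cdot)}\,d\sigma=0$ as well. By density, $\Pi-P_*(t,\cdot)$ is orthogonal to $PW_t$ in $L^2(\sigma)$.

By \eqref{krein}, $P_*(t,\cdot)-1=-\U(a\one_{[0,t]})$. So $\U^*(\Pi-1)=-a$ on $[0,t]$ for every $t$. The function $\U^*(g-1)$ vanishes outside $[0,r]$. Hence $\|a\one_{(r,\infty)}\|_2\le\|\U^*(\Pi-g)\|_2\le\|\Pi-g\|_{L^2(\sigma)}$.
\end{proof}

Let $\Phi_n\in H^2$ have real part $u^{(n)}/2$ on $\R$. Take a Schwartz function $\kappa$ with $\int\kappa=1$ and with Fourier transform supported in $[-1,1]$. Put
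\[
g(x)=\int_\R\kappa(\xi)\,e^{\Phi_n(x-\xi/t_n)}\,d\xi.
\]
Since $u^{(n)}$ is bounded, $e^{\Phi_n}-1\in H^2$, and so $g-1\in PW_{t_n}$. The inequality $|e^\zeta-1|\le|\zeta|\max(1,e^{\operatorname{Re}\zeta})$ and \eqref{log} give
\[
\|ge^{-\Phi_n}-1\|_2\le\int_\R|\kappa(\xi)|(2+|\xi|)^C\,\|\Phi_n(\cdot-\xi/t_n)-\Phi_n\|_2\,d\xi\le\frac C{t_n}\|(u^{(n)})'\|_2.
\]
As $\operatorname{Re}(\Phi_n-\Phi)\le0$, we also have $|g/\Pi-1|\le|ge^{-\Phi_n}-1|+|\Phi-\Phi_n|$. Combining Lemma \ref{tail} with \eqref{approx} and \eqref{lac}, we obtain
\[
2^{n/2}\Bigl(\int_{t_n}^\infty|a|^2\Bigr)^{1/2}\le C\,2^{n/2}\sum_k\min\Bigl(1,\frac{t_k}{t_n}\Bigr)\eps_k\le C\sum_k2^{-|n-k|/10}\,2^{k/2}\eps_k.
\]
The right side is square-summable in $n$ by Young's inequality. Therefore
\[
\int_0^\infty|a|^2W\,dt\le W(1)\Bigl(\int_0^1|a|^2+\sum_{n\ge0}2^{n+1}\int_{t_n}^\infty|a|^2\Bigr)<\infty,
\]
and Theorem \ref{T4} is proved.\qed

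\begin{thebibliography}{99}
\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.
\bibitem{BD} R.~Bessonov and S.~Denisov, Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials, \emph{J. Funct. Anal.} 280 (2021); arXiv:1911.11280.
\bibitem{BN} R.~Bessonov and A.~Nicolau, From local to global asymptotic behaviour of orthogonal polynomials, arXiv:2606.04640.
\bibitem{B} A.~Beurling, Ensembles exceptionnels, \emph{Acta Math.} 72 (1940), 1--13.
\bibitem{C} L.~Carleson, On convergence and growth of partial sums of Fourier series, \emph{Acta Math.} 116 (1966), 135--157.
\bibitem{CK} M.~Christ and A.~Kiselev, WKB asymptotic behavior of almost all generalized eigenfunctions for one-dimensional Schr\"odinger operators with slowly decaying potentials, \emph{J. Funct. Anal.} 179 (2001), 426--447.
\bibitem{DGO} D.~Damanik, S.~Guo and D.~C. Ong, Simon's OPUC Hausdorff dimension conjecture, \emph{Math. Ann.} 384 (2022).
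\bibitem{D1} S.~A. Denisov, Continuous analogs of polynomials orthogonal on the unit circle and Kre\u{\i}n systems, \emph{Int. Math. Res. Surv.} (2006), Art. ID 54517; arXiv:0908.4049.
\bibitem{D2} S.~A. Denisov, Pointwise behavior of $SU(1,1)$ nonlinear Fourier transform, arXiv:2605.25108.
\bibitem{G} P.~Gubkin, Mate-Nevai-Totik theorem for Krein systems, arXiv:2011.14374.
\bibitem{MNT} A.~M\'at\'e, P.~Nevai and V.~Totik, Szeg\H{o}'s extremum problem on the unit circle, \emph{Ann. of Math.} 134 (1991), 433--453.
\bibitem{MTT} C.~Muscalu, T.~Tao and C.~Thiele, A Carleson theorem for a Cantor group model of the scattering transform, \emph{Nonlinearity} 16 (2003), 219--246.
\bibitem{P1} A.~Poltoratski, Pointwise convergence of the non-linear Fourier transform, \emph{Ann. of Math.} 199 (2024); see also arXiv:2103.13349.
\bibitem{P2} A.~Poltoratski, A maximal estimate for the non-linear Fourier transform, arXiv:2608.24606.
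\bibitem{R} C.~Remling, Bounds on embedded singular spectrum for one-dimensional Schr\"odinger operators, \emph{Proc. Amer. Math. Soc.} 128 (2000), 161--171.
\bibitem{SZ} R.~Salem and A.~Zygmund, Capacity of sets and Fourier series, \emph{Trans. Amer. Math. Soc.} 59 (1946), 23--41.
\bibitem{S} E.~M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{Z} Z.~Zahorski, \"Uber die Menge der Punkte in welchen die Ableitung unendlich ist, \emph{T\^ohoku Math. J.} 48 (1941), 321--330.
\end{thebibliography}
\end{document}
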